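\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{{\rm d}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{Functional integrals over the $p$-adics at arbitrary coupling: universality, conformal invariance and anomalous dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the critical $\phi^4$ model over $\QQ_p^d$ for every field dimension $0<[\phi]<d/4$ and every positive coupling. Abdesselam, Chandra and Guadagni did this for $d=3$, small $\epsilon=d-4[\phi]$ and a narrow window of couplings. The limit does not depend on the coupling, is covariant under the $p$-adic M\"obius group, and has a convergent operator product expansion. The anomalous dimension of the squared field satisfies $\eta_{\phi^2}\ge 2\epsilon/3$, with asymptotic equality as $\epsilon\to0$. These results rest on a global analysis of the hierarchical renormalization group. Among potentials with convex derivative on the half-line, a nontrivial fixed point exists exactly when $\epsilon>0$. It is unique and hyperbolic, and it attracts the critical $\phi^4$ and Ising models. No small parameter and no computer assistance are used.
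\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Hierarchical models are the setting in which the Wilson-Fisher fixed point of the renormalization group (RG) is best understood. Even there, the known theorems are local. Bleher and Sinai~\cite{BS} constructed the fixed point of Dyson's model close to the upper critical dimension and proved that it attracts nearby critical data; see also~\cite{CE,GK} and the review~\cite{Bleher}. Koch and Wittwer~\cite{KW1,KW2} constructed it at the parameter value corresponding to three dimensions. For the differential equation known as the local potential approximation, Felder~\cite{Felder} found fixed points in all dimensions between two and four, and Lima~\cite{Lima} proved a uniqueness result from dimension three on. Hara, Hattori and Watanabe~\cite{HHW} followed a strongly coupled critical orbit to its end, with computer assistance, for the hierarchical Ising model in four dimensions. There the limit is Gaussian. We know of no such result with a non-Gaussian limit.

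The $p$-adic $\phi^4$ model is a continuum version of the hierarchical model. It perturbs the Gaussian field on $\QQ_p^d$ with covariance proportional to $|x-y|^{-2[\phi]}$. Put $\epsilon=d-4[\phi]$. Abdesselam, Chandra and Guadagni~\cite{ACG} removed both cut-offs from the mixed correlators of the field and of its square. They assumed that $d=3$, that the RG step $L$ is a large power of $p$, that $\epsilon$ is small depending on $L$, and that the coupling lies in an interval of length $O(\epsilon^{3/2})$. They proved scale invariance under $L^{\ZZ}$ and found the anomalous dimension $\eta_{\phi^2}=\frac23\epsilon+o(\epsilon)$. In the same regime, full scale invariance is proved in Chandra's thesis~\cite{Chandra}, and a pointwise representation of the correlators was announced in~\cite{Atalk}. Conformal invariance, the operator product expansion (OPE) and wider universality are among the goals of the program of~\cite{A1}.

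In this article we remove the restrictions on $d$, $L$, $\epsilon$ and the coupling, and we prove conformal invariance and the OPE. The range $\epsilon>0$ is optimal for our class of potentials. The precise statements are in \S\ref{statesec}.

Let us describe the method. The RG map is $F\mapsto P(F^q)$, where $q=p^d$ and $P$ is an Ornstein-Uhlenbeck operator in one real variable. By the Griffiths-Hurst-Sherman (GHS) inequality it preserves the property that $w=-(\log F)''$ increases on $(0,\infty)$. This gives compactness of critical orbits, and a Lyapunov function shows that they accumulate only at fixed points. The main difficulty is to prove, without knowing the fixed point, that it has just one relevant even direction besides the normalization. We use an exact identity which relates the components of $x^2$ and of $w$ along any even eigenfunction, through a cubic polynomial in the eigenvalue. The signs of these components are then determined by total positivity, because $1,w,w^2$ form a Chebyshev system. This locates the eigenvalues between the roots of the cubic. Uniqueness of the fixed point follows from hyperbolicity by a connectedness argument. Finally, the fixed point defines a Markov chain on the tree of balls of $\QQ_p^d$, and the field theory is the boundary value of this chain.

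Several ideas come from earlier work. The extension of hierarchical fields to the tree, and its relation to conformal invariance, go back to Lerner and Missarov~\cite{LM,Lerner}. Boundary laws for Markov chains on trees are classical~\cite{Zachary}. The form of the $p$-adic OPE is due to Melzer~\cite{Melzer}, and its derivation from the eigenfunctions of a Markov chain appears in~\cite{HSSS}. The two explicit odd eigenfunctions and the relations of Lemma~\ref{idlem} are hierarchical counterparts of the shadow relation and of the relations between OPE coefficients found for the long-range Ising model in~\cite{PRRZ}. The Lyapunov function is that of the nonlinear power method~\cite{Boyd}. The estimate in Lemma~\ref{explem} follows the K{\oe}nigs-type argument of~\cite{ACG}, and nearest-neighbor bounds on correlators are used as in~\cite{A2}.

Two limitations should be stated. We do not treat the model over $\RR^d$. Also, while the correlators of the squared field at distinct points converge for all $\epsilon>0$, its smeared moments converge if and only if its dimension is less than $d/2$. We prove that this condition holds for small $\epsilon$, but we do not determine the exact set of parameters where it does.

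\section{Preliminaries}

\subsection{The tree of balls}

Fix a prime $p$ and an integer $d\ge1$, and let $q=p^d$. We equip $\QQ_p^d$ with the maximum norm and with the Haar measure which gives mass one to $\ZZ_p^d$. Test functions are real, locally constant and compactly supported. They form a space $S(\QQ_p^d)$ of countable dimension. Convergence in law on its dual $S'(\QQ_p^d)$ means convergence of finite-dimensional marginals.

Let $B_k(x)$ be the closed ball of radius $p^k$ around $x$, and let $\Lambda_k=B_k(0)$. Each ball $B$ has a parent $B^+$ and $q$ children. The balls thus form a $(q+1)$-regular tree $\mathbb T$, whose set of ends is $\QQ_p^d\cup\{\infty\}$. The {\em M\"obius group} is the automorphism group of $\mathbb T$ acting on the ends. It contains the isometries, the dilations by powers of $p$, and the inversion; see~\cite{LM,A1}. If $h$ is in this group and $x,h(x)\ne\infty$, there is a number $|h'(x)|\in p^{\ZZ}$ such that, for all sufficiently negative $k$, $h$ sends $B_k(x)$ to the ball of radius $p^k|h'(x)|$ around $h(x)$.

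\subsection{Total positivity}\label{tpsec}

Functions $f_0,\dots,f_k$ form a {\em positive system} on an interval if $\det[f_i(x_j)]>0$ whenever $x_0<\dots<x_k$. A kernel is strictly totally positive if all its ordered minors are positive. This holds for $e^{xy}$ on $\RR$, and for $\cosh(xy)$ and $\sinh(xy)$ on $(0,\infty)$~\cite{Karlin}. Andr\'eief's identity
\[
\det\Big[\int f_ig_j\Big]=\int_{y_0<\dots<y_k}\det[f_i(y_j)]\,\det[g_i(y_j)]
\]
shows that the matrix of pairings of two positive systems has positive determinant. It also shows that a strictly totally positive kernel maps positive systems to positive systems, and preserves the monotonicity of a ratio $f_1/f_0$ with $f_0>0$.

Let $\gamma$ be the standard Gaussian measure and let $\zeta$ have law $\gamma$. The Ornstein-Uhlenbeck semigroup is
\[
P_th(x)=\EE\,h\big(e^{-t}x+\sqrt{1-e^{-2t}}\,\zeta\big),\qquad\text{with generator }\ \cL=\partial^2-x\partial .
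\]
Up to rescaling and positive factors, its kernel is $e^{xy}$ on the line, $\cosh(xy)$ on even functions and $\sinh(xy)$ on odd functions. So the facts above apply to it.

\subsection{The GHS inequality}

We use the following theorem of Ellis, Monroe and Newman~\cite{EMN}. Let $V_1,\dots,V_n$ be even $C^1$ functions which tend to infinity and whose derivatives are convex on $[0,\infty)$. Let $J_{ij}\ge0$, and suppose that
\[
Z(h)=\int_{\RR^n}\exp\Big(\sum_{i<j}J_{ij}\sigma_i\sigma_j+\sum_ih_i\sigma_i-\sum_iV_i(\sigma_i)\Big)\dd\sigma
\]
is finite for all $h$. Then all third partial derivatives of $\log Z$ are nonpositive when all $h_i\ge0$. These derivatives vanish at $h=0$, so the fourth cumulants at $h=0$ are nonpositive too.

\subsection{Products of operators}

\begin{Lemma}\label{prodlem}
Let $A,A_1,A_2,\dots$ be bounded operators on a Banach space. Suppose $\sum\|A_n-A\|<\infty$ and $A^j\to\Pi$ in norm. Then the products $A_n\cdots A_m$ and $A_m\cdots A_n$, $m\le n$, are uniformly bounded. They converge when $n\to\infty$ with $m$ fixed, and they tend to $\Pi$ when $m$ and $n-m$ tend to infinity.
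\end{Lemma}

\pf
Let $C=\sup_{j\ge0}\|A^j\|$. Expanding in the differences $A_i-A$, we see that either product is within $C(\exp(C\sum_{i\ge m}\|A_i-A\|)-1)$ of $A^{n-m+1}$. This gives the first and last claims. For the second, split the product at a large index and apply the last claim to the factors beyond it.
\qed

\section{Formal statement of the results}\label{statesec}

Let $0<[\phi]<d/2$ and $\epsilon=d-4[\phi]$. We use throughout the constants
\[
a=p^{-[\phi]},\qquad b=\frac1{qa},\qquad\tau=1-a^2,\qquad\theta=\frac\tau a,\qquad\kappa=\frac{qa^2-1}{q\tau}.
\]
They satisfy $qa^2>1$, $qa^4=p^\epsilon$ and $\theta\kappa=a-b>0$. For $r\in\ZZ$, let $\mu_{C_r}$ be the centered Gaussian measure with covariance
\[
C_r(x)=\sum_{n\ge r}a^{2n}\big[{\bf 1}\{|x|\le p^n\}-q^{-1}{\bf 1}\{|x|\le p^{n+1}\}\big].
\]
Let $\mathcal V$ be the convex set of even $C^2$ functions $V$ such that $V'$ is convex on $[0,\infty)$ and $V(\sigma)/\sigma^2\to\infty$. For $V\in\mathcal V$, $\mu\in\RR$ and $s>r$, define the probability measure
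\[
\dd\nu_{r,s}(\phi)\propto\exp\Big(-q^{-r}\int_{\Lambda_s}\big\{V(a^{-r}\phi(x))+\mu a^{-2r}\phi(x)^2\big\}\dd x\Big)\dd\mu_{C_r}(\phi),
\]
with expectations $\langle\cdots\rangle_{r,s}$. The renormalized square is
\[
N_r[\phi^2](x)=Z_2^{\,r}\big(Y_2\,\phi(x)^2-Y_0\,a^{2r}\big).
\]
For $d=3$ and $V(\sigma)=g\sigma^4$ these are the objects of~\cite{ACG}. Wick ordering only shifts $\mu$ and $Y_0$, and the choice $L=p^l$ only restricts $r$ and $s$ to multiples of $l$.

\begin{Theorem}\label{mainthm}
Let $0<[\phi]<d/4$. There are numbers $0=\Delta_0<\Delta_1<\Delta_2<\cdots$, constants $C_{ijk}$ and $c_\phi>0$, and locally constant functions $\langle\cO_{i_1}(x_1)\cdots\cO_{i_n}(x_n)\rangle$ of distinct points, all depending only on $p$, $d$ and $[\phi]$, with the following properties. Put $\eta_{\phi^2}=2\Delta_2-4[\phi]$ and $Z_2=p^{-\eta_{\phi^2}/2}$. For every $V\in\mathcal V$ there are $\mu=\mu_{\rm c}(V)$, $Y_0$ and $Y_2>0$ for which the statements below hold. Limits are taken as $r\to-\infty$ and $s\to\infty$, at arbitrary relative rates.

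1) At distinct points,
\[
\Big\langle\prod_{i=1}^n\phi(x_i)\prod_{j=1}^mN_r[\phi^2](y_j)\Big\rangle_{r,s}\longrightarrow
c_\phi^n\Big\langle\prod_{i=1}^n\cO_1(x_i)\prod_{j=1}^m\cO_2(y_j)\Big\rangle .
\]

2) We have $\langle\cO_i(x)\cO_j(y)\rangle=\delta_{ij}|x-y|^{-2\Delta_i}$. For every M\"obius transformation $h$ which sends no $x_j$ to $\infty$,
\[
\Big\langle\prod_j\cO_{i_j}(x_j)\Big\rangle=\prod_j|h'(x_j)|^{\Delta_{i_j}}\Big\langle\prod_j\cO_{i_j}(h(x_j))\Big\rangle .
\]

3) Inside any correlator whose other points $z$ satisfy $|z-y|>|x-y|$, one has the absolutely convergent expansion
\[
\cO_i(x)\cO_j(y)=\sum_{k\ge0}C_{ijk}\,|x-y|^{\Delta_k-\Delta_i-\Delta_j}\,\cO_k(y).
\]

4) The dimensions satisfy
\[
\Delta_1=[\phi],\qquad2[\phi]+\frac\epsilon3\le\Delta_2<\Delta_3=d-[\phi],\qquad d<\Delta_4<2(d-[\phi]).
\]
In particular $\eta_{\phi^2}\ge\frac23\epsilon$. For fixed $p$ and $d$, $\eta_{\phi^2}=\frac23\epsilon+o(\epsilon)$ as $\epsilon\to0$, so that $\Delta_2<d/2$ for small $\epsilon$.

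5) The field $\phi$ converges in law and in moments as a random element of $S'(\QQ_p^d)$. If $\Delta_2<d/2$, so does the pair $(\phi,N_r[\phi^2])$. The limiting moments determine the limiting law. They are the absolutely convergent integrals of the functions in 1) against the test functions. If $\Delta_2\ge d/2$, the second moment of $N_r[\phi^2]({\bf 1}_{\ZZ_p^d})$ tends to infinity.

6) The limit of $\phi({\bf 1}_{\ZZ_p^d})$ has strictly negative fourth cumulant.
\end{Theorem}

We now state the underlying theorem about the RG. Let $t_0=-\log a$ and $P=P_{t_0}$. The RG map is
\[
RF=P(F^q).
\]
It is a polynomial map on the Banach space $\cB$ of bounded continuous real functions on $\RR$, and on the subspace $\cB_{\rm ev}$ of even ones. For positive $F$ we always write $u=-\log F$ and $w=u''$. Let $\mathcal G$ be the set of smooth positive $F\in\cB_{\rm ev}$ for which $w$ is nondecreasing on $[0,\infty)$. A {\em nontrivial fixed point} is an $F_*\in\mathcal G$ with $RF_*=F_*$ and $w$ not constant. We say that $F$ is {\em attracted} by $F_*$ if $R^n(cF)\to F_*$ in $\cB$ for some $c>0$.

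An {\em admissible family} is a $C^1$ curve $\mu\mapsto F_1$ from $\RR$ to $\cB_{\rm ev}$, with values in $\mathcal G$, of the form
\begin{equation}\label{lapeq}
F_1(x)\propto e^{-\kappa_1x^2/2}\int e^{\sigma x}\,\dd\rho_1(\sigma).
\end{equation}
Here $\kappa_1>0$ is fixed, and $\rho_1$ is an even probability measure which integrates $e^{A\sigma^2}$ for all $A$. We require $-\partial_\mu\log F_1$ to be nondecreasing and nonconstant on $(0,\infty)$. We also require the variance of $\rho_1$ to tend to $0$ as $\mu\to\infty$, and to $\infty$ as $\mu\to-\infty$. The two main examples are
\begin{align}
F_1(x)&=\EE\,e^{-V(\sigma)-\mu\sigma^2}\quad\text{with }\sigma=\sqrt{\kappa_1}\,x+\zeta,\ V\in\mathcal V,\label{Vfam}\\
F_1(x)&=e^{-\kappa_1x^2/2}\cosh(e^{-\mu}x).\label{Ifam}
\end{align}
For (\ref{Vfam}), membership in $\mathcal G$ is the GHS inequality, and the monotonicity condition follows from \S\ref{tpsec}. The iterates $F_{n+1}=RF_n$ keep the form (\ref{lapeq}), with data $\kappa_n,\rho_n$ given in \S\ref{critsec}. Let $M_n^2$ be the variance of $\rho_n$. For $\kappa_1=\kappa$ the recursion for $\rho_n$ is Dyson's block spin recursion, and (\ref{Ifam}) is his Ising model.

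\begin{Theorem}\label{RGthm}
1) If $\epsilon>0$, there is exactly one nontrivial fixed point $F_*$. The differential of $R$ at $F_*$, on $\cB_{\rm ev}$, has two simple eigenvalues greater than one, one of which is the trivial eigenvalue $q$. The rest of its spectrum lies in $[0,1)$. Every admissible family has a unique $\mu_{\rm c}$ at which $F_1$ is attracted by $F_*$. Moreover $M_n\to0$ for $\mu>\mu_{\rm c}$, and $M_n\to\infty$ for $\mu<\mu_{\rm c}$.

2) If $\epsilon\le0$, there is no nontrivial fixed point. For every admissible family there is a nonempty compact interval of values of $\mu$ on which $F_n/F_n(0)\to1$ locally uniformly. Outside this interval $M_n$ tends to $0$ or to $\infty$.
\end{Theorem}

\section{Definition of the RG and basic identities}

\subsection{The model on the tree}\label{treesec}

Let $(X_B)$ be the Gaussian Markov field on $\mathbb T$ with marginals $\gamma$ and transition operator $P$ across each edge. Call the balls of radius $p^r$ {\em cells}. For a cell $B$ put $\sigma_B=\sqrt\kappa\,X_{B^+}+\zeta_B$, with independent standard Gaussian variables $\zeta_B$. The field $a^nX_{B_n(x)}$ has covariance $\tau\sum_{m\ge n}a^{2m}{\bf 1}\{|x-y|\le p^m\}$. Since $\kappa\tau/a^2=1-1/(qa^2)$, the field $\phi(x)=a^r\sigma_{B_r(x)}$ has covariance $C_r$. We may therefore realize $\nu_{r,s}$ by weighting the Gaussian law of $(X,\sigma)$ with $e^{-V(\sigma_B)-\mu\sigma_B^2}$ for each cell $B\subset\Lambda_s$.

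Let $F_1$ be given by (\ref{Vfam}) with $\kappa_1=\kappa$, let $F_{n+1}=RF_n$, and put
\[
L_nh=P(F_n^{q-1}h),\qquad\text{so that }\ DR(F_n)=qL_n\ \text{ and }\ L_nF_n=F_{n+1}.
\]
Integrating out everything below a ball $B\subset\Lambda_s$ of radius $p^{r+n}$ produces the factor $F_n(X_B)^q$. Integrating out everything outside $\Lambda_m$ produces the factor $A_m(X_{\Lambda_m})$, where
\[
A_m=L_{m+1-r}\cdots L_{s-r}1 .
\]
Both facts follow by induction from the Markov property. Thus, for $r<k\le m\le s$, the variables $X_B$ with $B\subset\Lambda_m$ of radius at least $p^k$ have, relative to their Gaussian law, a density proportional to
\begin{equation}\label{denseq}
A_m(X_{\Lambda_m})\prod_{B\subset\Lambda_m\text{ of radius }p^k}F_{k-r}(X_B)^q .
\end{equation}
Given these variables, the subtrees below the different balls of radius $p^k$ are independent.

\subsection{One step of the RG}

Let $F$ be smooth, even and positive, with $w$ bounded and $\hat F=RF$ finite. Define the Markov operator $Th=P(F^qh)/\hat F$. Its kernel is proportional to $\exp(xy/\theta-y^2/2\tau-qu(y))\,\dd y$. Writing ${\rm Cov}$ and ${\rm Var}$ for this law of $y$, we have $(Th)'=\theta^{-1}{\rm Cov}(y,h)$. Differentiating $\hat F$ either on the kernel or by means of $\partial P=aP\partial$ gives
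\begin{equation}\label{meaneq}
Tx=ax-\theta\hat u',\qquad Tu'=b\hat u'.
\end{equation}
Differentiating these relations once more, and using $\partial^2P=a^2P\partial^2$, gives
\begin{equation}\label{vareq}
{\rm Var}(y)=\theta a-\theta^2\hat w,\qquad{\rm Cov}(y,u')=\theta b\hat w,\qquad{\rm Var}(u')=q^{-1}Tw-b^2\hat w .
\end{equation}
In particular $\hat w\le a/\theta$ and
\begin{equation}\label{wsupeq}
\hat w\le qa^2\,Tw .
\end{equation}
Since $\theta\kappa=a-b$, we also get from (\ref{meaneq})
\begin{equation}\label{xieq}
T(x-u'/\kappa)=a\,(x-\hat u'/\kappa).
\end{equation}

\subsection{The interpolating flow}\label{flowsec}

Let $F\in\mathcal G$ be the image under $P$ of a bounded function. For $0\le t\le t_0$ put
\[
H_t=P_t(F^q),\qquad U_t=-\log H_t,\qquad W_t=U_t'',\qquad\cD_t=\cL-2U_t'\partial .
\]
The GHS inequality for one variable shows that $H_t\in\mathcal G$. The same argument shows that $R$ preserves $\mathcal G$. The computation which gave (\ref{wsupeq}) yields
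\begin{equation}\label{Wsupeq}
W_t\le qe^{-2t}P_t(F^qw)/H_t .
\end{equation}
Also $W_t\ge W_t(0)$, so $W_t(x)$ is bounded on $[0,t_0]\times\RR$. From $\partial_tU=\cL U-U'^2$ we obtain
\begin{equation}\label{floweq}
(\partial_t-\cD_t)U'=-U',\qquad(\partial_t-\cD_t)W=-2W-2W^2,\qquad(\partial_t-\cD_t)U'''=-(3+6W)U'''.
\end{equation}
For any smooth $h_t$ one has $(\partial_t-\cL)(H_th_t)=H_t(\partial_t-\cD_t)h_t$. Define the Markov operators
\[
K_th=P_{t_0-t}(H_th)/H_{t_0},\qquad\text{so that }\ K_0=T,\quad K_{t_0}={\rm Id}.
\]
If $H_th_t$ and $H_t(\partial_t-\cD_t)h_t$ are bounded, Duhamel's formula gives
\begin{equation}\label{Duheq}
\frac{\dd}{\dd t}K_th_t=K_t(\partial_t-\cD_t)h_t .
\end{equation}

\section{The spectrum at a nontrivial fixed point}\label{specsec}

In this section $F$ is any nontrivial fixed point. The function $w$ is analytic, bounded and not constant, so it is strictly increasing on $[0,\infty)$. The same is true of each $W_t$, since otherwise $H_t$, and hence $F$, would be Gaussian or constant. Because $F$ is bounded, $w(\infty)>0$. Therefore $F$ and the $H_t$ have Gaussian decay, uniformly in $t$. This justifies all our uses of (\ref{Duheq}).

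\subsection{Oscillation properties}

Let $\pi$ be the probability measure proportional to $F^{q+1}\gamma$, and let $L_*h=P(F^{q-1}h)=F\,T(h/F)$.

\begin{Lemma}\label{osclem}
The operator $T$ is self-adjoint on $L^2(\pi)$. It has an orthonormal eigenbasis $\psi_0=1,\psi_1,\dots$ with eigenvalues $1=\lambda_0>\lambda_1>\dots>0$. The function $\psi_k$ has exactly $k$ sign changes and parity $(-1)^k$. The signs can be chosen so that $(\psi_0,\psi_2,\dots,\psi_{2k})$ and $(\psi_1,\psi_3,\dots,\psi_{2k+1})$ are positive systems on $(0,\infty)$. Each $\psi_k$ has all moments under $\pi$. The operator $L_*$ is compact on $\cB$, and its nonzero spectrum consists of the algebraically simple eigenvalues $\lambda_k$, with eigenvectors $F\psi_k$.
\end{Lemma}

\pf
The operator $T$ is unitarily equivalent to $F^{(q-1)/2}PF^{(q-1)/2}$ on $L^2(\gamma)$, which is Hilbert-Schmidt, positive and injective. We recall the classical oscillation argument~\cite{Karlin}. The $(k+1)$-th exterior power of $T$ has a strictly positive kernel on $\{x_0<\dots<x_k\}$. By the Perron-Frobenius theorem its top eigenvalue $\lambda_0\cdots\lambda_k$ is simple, and its eigenfunction $\det[\psi_i(x_j)]$ does not vanish. Hence $\lambda_k>\lambda_{k+1}$ and $\psi_k$ has at most $k$ zeros. If $\psi_k$ had $j<k$ sign changes, some combination of $\psi_0,\dots,\psi_j$ would have the same ones, contradicting orthogonality. The parity follows from simplicity. The same argument on the half-line, for even and for odd functions, gives the positive systems.

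Now let $E$ be a Banach space, continuously and densely embedded in $L^2(\pi)$, on which $T$ acts compactly. Its nonzero eigenvalues on $E$ are among the $\lambda_k$, and they are algebraically simple by self-adjointness. Every $\lambda_k$ occurs, since otherwise $T-\lambda_k$ would have dense range in $L^2(\pi)$. So $\psi_k\in E$. This applies to $E=F^{-1}\cB$, because $L_*$ maps the unit ball of $\cB$ to an equicontinuous set dominated by $P(F^{q-1})$, which vanishes at infinity. It also applies to $E=L^j(\pi)$ for $2\le j<\infty$. Indeed, an operator which is compact on $L^2$ and bounded on $L^\infty$ is compact on these spaces~\cite{Kras}.
\qed

\medskip
Write $[f]_k=\int f\psi_k\,\dd\pi$. By \S\ref{tpsec} and orthogonality, we have the following sign rules for even functions $f,g$ on $(0,\infty)$:
\begin{align}
f\text{ strictly increasing}&\ \Longrightarrow\ [f]_2>0,\label{rule2}\\
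(1,f,g)\text{ a positive system}&\ \Longrightarrow\ [f]_2[g]_4-[f]_4[g]_2>0 .\label{rule4}
\end{align}

\begin{Lemma}\label{oddlem}
We have $\lambda_1=a$ and $\lambda_3=b$. The function $u'$ is a multiple of $\psi_3$, and $\xi=x-u'/\kappa$ is a positive multiple of $\psi_1$. Moreover $w(0)<0$.
\end{Lemma}

\pf
By (\ref{meaneq}) and (\ref{xieq}), $\xi$ and $u'$ are odd eigenfunctions with eigenvalues $a>b$. They are respectively strictly concave and strictly convex on $[0,\infty)$, so each has at most three sign changes. Hence they are multiples of $\psi_1$ and $\psi_3$, in this order. As $u'$ then has a positive zero, $w(0)<0$ and $\xi'(0)>0$.
\qed

\subsection{Hyperbolicity}

\begin{Lemma}\label{idlem}
Let $k\ge2$ be even, and write $\lambda=\lambda_k$ and $[\,\cdot\,]=[\,\cdot\,]_k$. Then
\begin{align}
(\lambda-b^2)\,[w-u'^2]&=\lambda(1-q^{-1})\,[w],\label{id1}\\
(\lambda-q^{-1})\,[xu']&=\theta b\,[w-u'^2],\label{id2}\\
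(a^2-\lambda)\,[x^2]&=\theta b^{-1}(\lambda+q^{-1})\,[xu'].\label{id3}
\end{align}
Consequently, with $\Xi(\lambda)=(\lambda-a^2)(\lambda-q^{-1})(\lambda-b^2)$,
\begin{equation}\label{cubic}
\Xi(\lambda)\,[x^2]=-\theta^2\lambda(\lambda+q^{-1})(1-q^{-1})\,[w].
\end{equation}
\end{Lemma}

\pf
From (\ref{meaneq}), (\ref{vareq}) and $ab=q^{-1}$ we get
\begin{align*}
T(u'^2)&=q^{-1}Tw-b^2(w-u'^2),\\
T(xu')&=q^{-1}xu'+\theta b\,(w-u'^2),\\
T(x^2)&=a^2x^2-2a\theta\,xu'-\theta^2(w-u'^2)+\tau .
\end{align*}
Pair these with $\psi_k$. The first two give (\ref{id1}) and (\ref{id2}). The third gives (\ref{id3}) once $[w-u'^2]$ is eliminated by (\ref{id2}). Combining the three relations gives (\ref{cubic}).
\qed

\begin{Lemma}\label{signlem}
We have $[x^2]_2>0$, $[w]_2>0$, $[x^2]_4>0$ and $[w]_4<0$.
\end{Lemma}

\pf
The first two inequalities follow from (\ref{rule2}). The derivative of $xu'$ with respect to $x^2$ is $(u'/x+w)/2$, which is strictly increasing. So $(1,x^2,xu')$ is a positive system. By (\ref{id3}), $[xu']_k=\varrho(\lambda_k)[x^2]_k$, where
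\[
\varrho(\lambda)=\frac b\theta\cdot\frac{a^2-\lambda}{\lambda+q^{-1}}
\]
is strictly decreasing. Then (\ref{rule4}) reads $[x^2]_2[x^2]_4(\varrho(\lambda_4)-\varrho(\lambda_2))>0$. Hence $[x^2]_4>0$.

For the last inequality put $I_k(t)=[K_tW_t]_k$ and $J_k(t)=[K_t(W_t^2)]_k$. By (\ref{floweq}) and (\ref{Duheq}), $I_k'=-2I_k-2J_k$. Since $W_t$ is strictly increasing, $(1,W_t,W_t^2)$ is a positive system, and so is its image $(1,K_tW_t,K_t(W_t^2))$. The sign rules give $I_2>0$ and $I_2J_4-I_4J_2>0$. Therefore
\[
\Big(\frac{I_4}{I_2}\Big)'=-2\,\frac{I_2J_4-I_4J_2}{I_2^2}<0 .
\]
Now $W_0=qw$ and $W_{t_0}=w$, so $I_k(0)=q\lambda_k[w]_k$ and $I_k(t_0)=[w]_k$. We conclude that
\[
\frac{[w]_4}{[w]_2}<\frac{\lambda_4}{\lambda_2}\cdot\frac{[w]_4}{[w]_2}.
\]
Since $\lambda_4<\lambda_2$, this forces $[w]_4<0$.
\qed

\begin{Proposition}\label{hypprop}
At every nontrivial fixed point, $b^2<\lambda_4<q^{-1}<\lambda_2<a^2$.
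\end{Proposition}

\pf
By (\ref{cubic}) and Lemma~\ref{signlem}, $\Xi(\lambda_2)<0<\Xi(\lambda_4)$. The roots of $\Xi$ are $b^2<q^{-1}<a^2$. Thus $\lambda_4>b^2$. Then $\lambda_2>b^2$, so $\lambda_2\in(q^{-1},a^2)$. Then $\lambda_4<a^2$, so $\lambda_4\in(b^2,q^{-1})$.
\qed

\subsection{Two further inequalities}

Put $\xi_t=e^{-t}x-c_tU_t'$, where $c_0=1/(q\kappa)$ and $\dot c_t=c_t+2e^{-t}$. Then $\xi_0=\xi$, and (\ref{floweq}) gives $(\partial_t-\cD_t)\xi_t=0$. Hence $\xi_t=P_t(F^q\xi)/H_t$ and $K_t\xi_t=\xi_{t_0}=a\xi$. On $(0,\infty)$ the function $\xi_t$ is positive, and it is strictly concave because $c_t>0$. So $\xi_t'$ is positive and strictly decreasing there.

\begin{Proposition}\label{nogoprop}
A nontrivial fixed point can exist only if $\epsilon>0$.
\end{Proposition}

\pf
We have $(\partial_t-\cD_t)\xi_t^3=-6\xi_t\xi_t'^2$. So (\ref{Duheq}) gives
\[
(a^3-b)\,[\xi^3]_3=-6\int_0^{t_0}[K_t(\xi_t\xi_t'^2)]_3\,\dd t .
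\]
If $f$ is odd and $f/\psi_1$ is strictly increasing on $(0,\infty)$, then $[f]_3>0$ by \S\ref{tpsec}. This shows $[\xi^3]_3>0$. The ratio $K_t(\xi_t\xi_t'^2)/K_t\xi_t$ is strictly decreasing, so the integrand is negative. Hence $a^3>b$, which means $qa^4>1$.
\qed

\begin{Proposition}\label{etaprop}
At every nontrivial fixed point, $\lambda_2^3\le a^2/q$.
\end{Proposition}

\pf
We work on $x>0$. By (\ref{floweq}) and the strong maximum principle, $U_t'''>0$ for $t>0$, and also for $t=0$ since $U_0'''=qU_{t_0}'''$. Let
\[
\Theta_t=\xi_t^{2/3}(U_t''')^{1/3},\qquad\text{so that }\ \Theta_{t_0}=a^{2/3}q^{-1/3}\,\Theta_0 .
\]
The weighted geometric mean is concave. Hence (\ref{floweq}) implies $(\partial_t-\cD_t)\Theta_t\ge-(1+2W_t)\Theta_t$.

Let $h$ be smooth and even, with $h'$ compactly supported in $(0,\infty)$ on this half-line and $0\le h'\le\Theta_0$. The function $h_t=P_t(F^qh)/H_t$ solves $(\partial_t-\cD_t)h_t=0$, so $(\partial_t-\cD_t)h_t'=-(1+2W_t)h_t'$. Moreover $H_th_t'$ is bounded and vanishes at $x=0$. Thus $H_t(h_t'-\Theta_t)$ is a subsolution for $\partial_t-\cL+1+2W_t$, is bounded above, and is nonpositive on the parabolic boundary. The maximum principle gives $(Th)'\le\Theta_{t_0}$.

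Let $n(y)=\int_{|x|>y}\psi_2\,\dd\pi$. This function is positive for $y>0$ and has Gaussian decay. We have $[h]_2=\int_0^\infty h'n$, and likewise for $Th$. Therefore
\[
\lambda_2\int_0^\infty h'n\le a^{2/3}q^{-1/3}\int_0^\infty\Theta_0\,n .
\]
The last integral is finite, since $\Theta_0\le\xi+qu'''$ and $u'''$ is integrable. Let $h'$ increase to $\Theta_0$.
\qed

\section{Local analysis of the RG}

Let $F_*$ be a nontrivial fixed point. By Lemma~\ref{osclem} and Proposition~\ref{hypprop}, the spectrum of $DR(F_*)=qL_*$ on $\cB_{\rm ev}$ consists of the simple eigenvalues $q$ and $q\lambda_2>1$ and of a subset of $[0,q\lambda_4]\subset[0,1)$. In particular $F_*$ is an isolated fixed point. We use the stable manifold theorem for $C^1$ maps of Banach spaces, which does not require invertibility~\cite{Ruelle}. It provides a $C^1$ manifold $W^{\rm s,loc}$ of codimension two through $F_*$ which every orbit converging to $F_*$ eventually enters. Orbits in $W^{\rm s,loc}$ converge exponentially fast, and tangent vectors to it are contracted along them.

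\begin{Lemma}\label{normlem}
If $F\in\cB_{\rm ev}$ is positive and $R^nF/(R^nF)(0)\to F_*/F_*(0)$ in $\cB$, then $F$ is attracted by $F_*$.
\end{Lemma}

\pf
Let $G_n$ be the multiple of $R^nF$ with $G_n(0)=F_*(0)$. Then $RG_n=z_nG_{n+1}$ with $z_n\to1$. Put $\log c_n=-\sum_{j\ge n}q^{n-j-1}\log z_j$. Then $c_n\to1$ and $R(c_nG_n)=c_{n+1}G_{n+1}$.
\qed

\begin{Lemma}\label{resplem}
Let $F_1\in\cB_{\rm ev}$ be positive and suppose $F_{n+1}=RF_n\to F_*$. Let $h_1\in\cB_{\rm ev}$ be such that $h_1/F_1$ is nondecreasing and nonconstant on $(0,\infty)$, and let $h_{n+1}=L_nh_n$. Then there are $v\in\RR$ and $c>0$ with
\[
\lambda_2^{-n}(h_n-vF_n)\longrightarrow cF_*\psi_2\quad\text{in }\cB .
\]
\end{Lemma}

\pf
Let $Q_nh=h-F_nh(0)/F_n(0)$, and define $Q_*$ similarly. Since $L_nF_n=F_{n+1}$, we have $Q_{n+1}L_n=Q_{n+1}L_nQ_n$. On $\{h\in\cB_{\rm ev}:h(0)=0\}$, the operators $\lambda_2^{-1}Q_{n+1}L_n$ converge exponentially fast to $\lambda_2^{-1}Q_*L_*$. The powers of the latter converge to a projection onto the line spanned by $Q_*(F_*\psi_2)$. By Lemma~\ref{prodlem}, for each $m$ and each $h\in\cB_{\rm ev}$,
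\[
\lambda_2^{m-n}Q_nL_{n-1}\cdots L_mh\longrightarrow\ell_m(h)\,Q_*(F_*\psi_2)\qquad(n\to\infty),
\]
where the linear forms $\ell_m$ converge in norm to $h\mapsto[h/F_*]_2$.

Write $h_n=Q_nh_n+v_nF_n$. Then $v_{n+1}-v_n=(L_nQ_nh_n)(0)/F_{n+1}(0)$, so $\lambda_2^{-n}(v_{n+1}-v_n)$ converges. Hence $v_n$ has a limit $v$, and $\lambda_2^{-n}(h_n-vF_n)$ converges. The limit solves $L_*h=\lambda_2h$, so it equals $cF_*\psi_2$, with $c=\lambda_2^{-m}\ell_m(h_m)$ for every $m$.

It remains to show $c>0$. If $h/F_m$ is nondecreasing on $(0,\infty)$, so is $(L_{n-1}\cdots L_mh)/F_n$, and thus $\ell_m(h)\ge0$. Fix a smooth, even, nonconstant $\chi$ whose derivative on $(0,\infty)$ is nonnegative and compactly supported. Then $[\chi]_2>0$, so $\ell_m(F_m\chi)>0$ for some large $m$. For $x>0$, the derivative of $h_m/F_m$ is a positive multiple of the covariance of $|y|\tanh(x|y|/\theta)$ with $(h_{m-1}/F_{m-1})(y)$, and so it is strictly positive. Therefore $h_m/F_m-\delta\chi$ is nondecreasing for small $\delta>0$. This gives $\ell_m(h_m)\ge\delta\ell_m(F_m\chi)>0$.
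\qed

\begin{Lemma}\label{translem}
Let $F(\vartheta,\mu)\in\cB_{\rm ev}$ and $\partial_\mu F(\vartheta,\mu)$ be continuous near $(\vartheta_0,\mu_0)$, where $\vartheta$ ranges over an interval. At $(\vartheta_0,\mu_0)$, suppose that $F$ is positive and attracted by $F_*$, and that $-\partial_\mu\log F$ is nondecreasing and nonconstant on $(0,\infty)$.

1) For each $\vartheta$ near $\vartheta_0$ there is $\mu$ near $\mu_0$ such that $F(\vartheta,\mu)$ is attracted by $F_*$.

2) If $R^N(c_0F(\vartheta_0,\mu_0))\in W^{\rm s,loc}$ with $c_0>0$, then $(c_0,\mu_0)$ is isolated among the pairs $(c,\mu)$ with $R^N(cF(\vartheta_0,\mu))\in W^{\rm s,loc}$.
\end{Lemma}

\pf
Take $c_0$ and $N$ as in 2), and apply Lemma~\ref{resplem} to $F_1=c_0F$ and $h_1=-c_0\partial_\mu F$. The differential of $(c,\mu)\mapsto R^{n-1}(cF)$ sends a fixed nonzero vector to a fixed nontrivial combination of $q^nF_n$ and $q^nh_n$. This is unbounded in $n$, because $q>q\lambda_2>1$. So the differential of $(c,\mu)\mapsto R^N(cF)$ is injective, and its range is complementary to the tangent space of $W^{\rm s,loc}$. Both claims follow from the implicit function theorem.
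\qed

\section{Global analysis of the RG}

\subsection{The critical set}\label{critsec}

Fix an admissible family. A Gaussian integration shows that $F_n$ has the form (\ref{lapeq}), with
\[
\kappa_{n+1}=\Gamma(\kappa_n),\qquad\Gamma(k)=\frac{qa^2k}{1+q\tau k}.
\]
The measure $\rho_{n+1}$ is the law of $b_nS$, where $S$ has law proportional to $e^{\beta_nS^2/2}\rho_n^{*q}(\dd S)$ and
\[
b_n=\frac a{1+q\tau\kappa_n},\qquad\beta_n=\frac\tau{1+q\tau\kappa_n}.
\]
The iterates of $\Gamma$ on $(0,\infty)$ converge to $\kappa$. So $\kappa_n\to\kappa$ and $b_n\to b$. Each $\rho_n$ integrates all the functions $e^{A\sigma^2}$, and $w_n$ increases from $w_n(0)=\kappa_n-M_n^2$ to $w_n(\infty)=\kappa_n$.

Write $F\preceq G$ if $G/F$ is nondecreasing on $(0,\infty)$. By \S\ref{tpsec}, $R$ preserves this order. In particular each $M_n$ is a nonincreasing function of $\mu$.

\begin{Lemma}\label{phaselem}
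There is a nonempty compact interval $I$ such that $M_n\to0$ for $\mu$ to the right of $I$, and $M_n\to\infty$ for $\mu$ to the left of $I$. For $\mu\in I$, the sequence $M_n$ is bounded and $w_n(0)\le0$ for all $n$.
\end{Lemma}

\pf
If $w_n(0)=k>0$, then $F_n\preceq e^{-kx^2/2}$. Hence $w_{n+j}(0)\ge\Gamma^j(k)\to\kappa$, and $M_{n+j}\to0$. The set of $\mu$ for which this happens for some $n$ is open and contains all large $\mu$.

Next we claim that $F_n\succeq e^{-\kappa_nx^2/2}\cosh(M_nx)$. Define $\Psi$ on $[1,\infty)$ by $\Psi(\cosh t)=t\sinh t$. It is convex, since its derivative is $1+t\coth t$, and $\Psi(c)/c$ is increasing. Let $c=\int\cosh(\sigma x)\dd\rho_n$. Jensen's inequality gives $c\ge\cosh(M_nx)$, and also
\[
\frac1c\int\sigma x\sinh(\sigma x)\,\dd\rho_n\ge\frac{\Psi(c)}c\ge M_nx\tanh(M_nx).
\]
This is the claim. Applying $R$ and comparing second derivatives at zero, we get
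\[
M_{n+1}^2\ge b_n^2M_n^2\ \frac{\EE\,\Sigma^2e^{\beta_nM_n^2\Sigma^2/2}}{\EE\,e^{\beta_nM_n^2\Sigma^2/2}},
\]
where $\Sigma$ is a sum of $q$ independent signs. The fraction is at least $q$, and it tends to $q^2$ as $M_n\to\infty$. Since $qb=1/a$, there are $n_0\ge2$ and $K$, independent of $\mu$, such that
\begin{equation}\label{loweq}
n\ge n_0,\ M_n>K\ \Longrightarrow\ M_{n+1}\ge a^{-1/2}M_n .
\end{equation}
The set of $\mu$ for which the hypothesis of (\ref{loweq}) holds for some $n$ is open. It contains all sufficiently negative $\mu$, since $M_{n+1}\ge b_nM_n$. On this set $M_n\to\infty$.

The two open sets are disjoint, and they are half-lines by monotonicity in $\mu$. Let $I$ be the complement of their union.
\qed

\subsection{Convergence of critical orbits}

Put $\tilde F_n=F_n/F_n(0)$.

\begin{Lemma}\label{omegalem}
Let $\mu\in I$. Then one of the following holds.

1) $F_1$ is attracted by a nontrivial fixed point, and $\tilde F_n\le Ce^{-cx^2}$ uniformly in $n$, for some $c>0$.

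2) $\tilde F_n\to1$ locally uniformly with all derivatives, and $\tilde F_n\le C_\delta e^{\delta x^2}$ uniformly in $n$, for every $\delta>0$.
\end{Lemma}

\pf
{\em Compactness.} Since $\kappa_n-w_n\le M_n^2$, the Laplace transform of $\rho_n$ is at most $e^{M_n^2x^2/2}$. So the $\rho_n$ are tight, and weak convergence of a subsequence gives locally uniform convergence of $\tilde F_n$ with all derivatives. Let $\Omega$ be the compact set of limit points of $\tilde F_n$. For $F\in\Omega$, the function $w$ is nondecreasing on $[0,\infty)$, it is bounded uniformly over $\Omega$, and $w(0)\le0$.

The measure $\rho_n^{*q}$ is proportional to $e^{-\beta_nS^2/2}$ times a dilation of $\rho_{n+1}$. This relation passes to weak limits. Hence, if $\tilde F_{n_j}\to F$, then $RF$ is finite and $\tilde F_{n_j+1}\to RF/RF(0)\in\Omega$.

{\em Behavior at infinity.} If some $F\in\Omega$ had $w(\infty)<0$, then by (\ref{wsupeq}) the value $w(\infty)=\sup w$ would tend to $-\infty$ under iteration. This is impossible, so $w(\infty)\ge0$ on $\Omega$. Let $\tilde F_{n_j}\to F$ and $\delta>0$. The ratio $u'(x)/x$ increases to $w(\infty)$. So there is $\ell$ with $u_{n_j}'(\ell)/\ell>w(\infty)-\delta$ for large $j$, and this inequality persists for $x\ge\ell$. Therefore, for large $j$,
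\begin{equation}\label{domeq}
\tilde F_{n_j}(x)\le C_\delta\exp\big(-(w(\infty)-\delta)x^2/2\big).
\end{equation}

{\em A Lyapunov function.} With norms in $L^{q+1}(\gamma)$ and pairings in $L^2(\gamma)$, let
\[
\Phi(F)=\frac{(F^q,PF^q)}{\|F\|^{2q}},\qquad\mathcal N(F)=\frac{\|RF\|}{\|F\|^q}.
\]
Both are unchanged when $F$ is multiplied by a constant. H\"older's inequality gives $\Phi(F)\le\mathcal N(F)$, with equality only if $RF$ is proportional to $F$. Since $\|RF\|^{q+1}=((RF)^q,PF^q)$, the Cauchy-Schwarz inequality for the positive operator $P$ gives $\mathcal N(F)^2\le\Phi(F)\Phi(RF)$. So $\Phi(RF)\ge\Phi(F)$, with equality only if $RF$ is proportional to $F$. By (\ref{domeq}) and dominated convergence, $\Phi$ equals $\lim\Phi(F_n)$ everywhere on $\Omega$. Thus $RF$ is proportional to $F$ for every $F\in\Omega$.

{\em Conclusion.} Let $F\in\Omega$. If $w(\infty)=0$, then $w\le0$. Integrating (\ref{wsupeq}) against the finite $T$-invariant measure $F^{q+1}\gamma$, and using $qa^2>1$, we get $w=0$ and $F=1$. If $w(\infty)>0$, a multiple of $F$ is a nontrivial fixed point. Such an $F$ is isolated in $\Omega$. Indeed, by the argument for (\ref{domeq}), convergence to $F$ within $\Omega$ is uniform on $\RR$, and nontrivial fixed points are isolated in $\cB_{\rm ev}$.

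Since all limit points are fixed by the normalized map, the distance between $\tilde F_n$ and $\tilde F_{n+1}$ tends to zero in any metric for local uniform convergence. So $\Omega$ is connected, and hence it is a single point. The lemma now follows from (\ref{domeq}) and Lemma~\ref{normlem}.
\qed

\begin{Lemma}\label{repellem}
If $\epsilon>0$, case 2) of Lemma~\ref{omegalem} does not occur.
\end{Lemma}

\pf
Let $\varphi>0$ be the Dirichlet ground state of $-\cL$ on $(0,\ell)$, with eigenvalue $E$. As $\ell\to\infty$, $E$ decreases to $1$, the lowest eigenvalue of $-\cL$ on odd functions. Fix $\ell$ such that $qa^{3+E}>1$. Suppose case 2) holds, and put
\[
G_n=\int_0^\ell\tilde F_n\,u_n'''\,\varphi\,\dd\gamma .
\]
Then $G_n\to0$. Also $G_n>0$, because $w_n$ is analytic, nondecreasing and nonconstant.

Run the flow of \S\ref{flowsec} from $F=\tilde F_n$. By (\ref{Wsupeq}) and dominated convergence, $W_t\le o(1)$ uniformly on $[0,t_0]\times[0,\ell]$ as $n\to\infty$. The function $Y_t=H_tU_t'''$ is nonnegative on $[0,\ell]$ and solves $\partial_tY=\cL Y-(3+6W)Y$. Integrate by parts against $\varphi$. The boundary terms are nonnegative, so
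\[
\frac{\dd}{\dd t}\int_0^\ell Y_t\varphi\,\dd\gamma\ge-(3+E+o(1))\int_0^\ell Y_t\varphi\,\dd\gamma .
\]
We have $Y_0=q\tilde F_n^qu_n'''$ and $Y_{t_0}=(1+o(1))\tilde F_{n+1}u_{n+1}'''$. Hence $G_{n+1}\ge(qa^{3+E}-o(1))G_n$. This contradicts $G_n\to0$.
\qed

\subsection{Proof of Theorem~\ref{RGthm}}

Part 2) follows from Proposition~\ref{nogoprop} and Lemmas~\ref{phaselem} and~\ref{omegalem}. Let $\epsilon>0$. By Lemmas~\ref{omegalem} and~\ref{repellem}, for each $\mu\in I$ the function $F_1$ is attracted by some nontrivial fixed point. Such fixed points therefore exist, and Proposition~\ref{hypprop} gives the spectral statement. Conversely, attraction by a nontrivial fixed point implies $M_n^2\to\kappa-w_*(0)\in(0,\infty)$, and so $\mu\in I$.

The nontrivial fixed points form a discrete subset of the separable space of continuous functions vanishing at infinity. So there are countably many of them. By part 2) of Lemma~\ref{translem}, each attracts $F_1$ for only countably many $\mu$. Thus the interval $I$ is countable, and it is a single point $\mu_{\rm c}$.

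To each $(V,\kappa_1)\in\mathcal V\times(0,\infty)$ we can now assign the fixed point which attracts the critical member of the family (\ref{Vfam}). By part 1) of Lemma~\ref{translem} and the uniqueness of $\mu_{\rm c}$, this assignment is locally constant along line segments. The parameter set is convex, so the assignment is a constant $F_*$.

Finally let $G=e^{-u}$ be any nontrivial fixed point, and consider
\[
F(g,\mu)=P\big(G^qe^{-gy^4-\mu y^2}\big),\qquad g\ge0,\quad|\mu|\text{ small}.
\]
As $G$ has Gaussian decay and $F(0,0)=G$, Lemma~\ref{translem} applies at $(0,0)$. So for some $g>0$ and some $\mu$, $F(g,\mu)$ is attracted by $G$. But this function is of the form (\ref{Vfam}), with $\kappa_1=a^2/\tau$ and $V(\sigma)=qu(\sqrt\tau\sigma)+g\tau^2\sigma^4\in\mathcal V$. Hence $G=F_*$.
\qed

\section{Control of the deviations from the bulk}

From now on $\epsilon>0$, $V\in\mathcal V$, $\kappa_1=\kappa$ and $\mu=\mu_{\rm c}$. The objects $T$, $\pi$, $\lambda_k$, $\psi_k$ are those of $F_*$. We multiply $F_1$ by the constant $c_0$ which makes $F_n\to F_*$; this constant cancels from all expectations. By Lemma~\ref{prodlem}, products of consecutive $L_n$ are uniformly bounded on $\cB$, and for fixed $m$
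\begin{equation}\label{Aeq}
A_m\longrightarrow c_*F_*\quad\text{in }\cB\quad\text{as }r\to-\infty,\ s\to\infty,\qquad c_*=\frac{\int F_*^q\,\dd\gamma}{\int F_*^{q+1}\dd\gamma}.
\end{equation}

For a polynomial $O$ of degree at most two, let
\[
F_1(y;x)=c_0\,\EE\,e^{-V(\sigma)-\mu\sigma^2+yO(\sigma)},\qquad\sigma=\sqrt\kappa\,x+\zeta .
\]
Let $F_n(y)=R^{n-1}F_1(y)$, $h_1=\partial_yF_1(0)$ and $h_{n+1}=L_nh_n$. Let $B\subset\Lambda_s$ have radius $p^{r+n}$. As in \S\ref{treesec}, given $X_B$ and the variables outside $B$, the conditional expectation of $O(\sigma_{B'})$ for a cell $B'\subset B$ is $(h_n/F_n)(X_B)$.

\begin{Lemma}\label{obslem}
There is $v\in\RR$ such that, for $O_1(\sigma)=\sigma$ and $O_2(\sigma)=\sigma^2-v$ respectively,
\[
\lambda_i^{-n}h_n\longrightarrow c_iF_*\psi_i\quad\text{in }\cB,\qquad i=1,2,
\]
with $c_1,c_2>0$. The constant $c_1$ does not depend on $V$.
\end{Lemma}

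\pf
For $i=2$ this is Lemma~\ref{resplem}. For $i=1$, Gaussian integration by parts and (\ref{xieq}) give
\[
h_n=\sqrt\kappa\,a^{n-1}F_n\cdot(x-u_n'/\kappa)=\sqrt\kappa\,a^{n-1}(xF_n+F_n'/\kappa).
\]
The last factor converges uniformly, by the Gaussian bound in Lemma~\ref{omegalem} and the smoothing property of $P$. Now use Lemma~\ref{oddlem}.
\qed

\medskip
We define $\Delta_k$ by $\lambda_k=p^{-\Delta_k}$, and we set $c_\phi=c_1$, $Y_2=1/c_2$ and $Y_0=v/c_2$. Then $Z_2=\lambda_2/a^2$, and
\[
\phi(x)=\lambda_1^rO_1(\sigma_{B_r(x)}),\qquad N_r[\phi^2](x)=c_2^{-1}\lambda_2^rO_2(\sigma_{B_r(x)}).
\]
For $i\in\{1,2\}$ and a ball $B$ of radius $p^k$, put $S_B=(q\lambda_i)^{r-k}\sum_{B'\subset B}O_i(\sigma_{B'})$, where the sum is over cells.

\begin{Lemma}\label{explem}
Suppose $q\lambda_i^2>1$, that is, $\Delta_i<d/2$. There are $y_0>0$ and $C$, independent of $B$, such that
\[
\limsup_{r\to-\infty,\ s\to\infty}\ \langle e^{yS_B}\rangle_{r,s}\le C\qquad\text{for }|y|\le y_0 .
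\]
\end{Lemma}

\pf
Let $\alpha=q\lambda_i$, so that $\alpha^2>q$. By Lemma~\ref{obslem}, $\|q^{n-1}h_n\|\le C_0\alpha^n$. We claim that, if $y_0$ is small and $\alpha^n|y|\le y_0$, then
\begin{equation}\label{booteq}
\|F_n(y)-F_n\|\le2C_0\alpha^n|y| .
\end{equation}
Put $D_j=F_j(y)-F_j-yq^{j-1}h_j$. Then $D_1=O(y^2)$, and $D_{j+1}=qL_jD_j+O(\|F_j(y)-F_j\|^2)$ as long as $F_j(y)$ stays bounded. If (\ref{booteq}) holds at all earlier times, then
\[
\|D_n\|\le C_1y^2\sum_{j=0}^{n-1}q^{n-j}\alpha^{2j}\le C_2\alpha^{2n}y^2,
\]
with constants independent of $n$ and of $y_0\le1$. This gives (\ref{booteq}) by induction if $C_2y_0\le C_0$.

By symmetry we may take $B=\Lambda_k$. With $n=k-r$,
\[
\langle e^{yS_B}\rangle_{r,s}=\frac{\int F_n(\alpha^{-n}y)^qA_k\,\dd\gamma}{\int F_n^qA_k\,\dd\gamma},
\]
and the lemma follows from (\ref{Aeq}) and (\ref{booteq}).
\qed

\section{Construction of the limit and invariance properties}

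\subsection{The correlators}

In this section $\EE$ refers to the Markov field $(X_B)$ on $\mathbb T$ with marginals $\pi$ and transition operator $T$ across each edge. It is well defined, and invariant under all automorphisms of $\mathbb T$, because $T$ is reversible. By (\ref{Aeq}), the law with density (\ref{denseq}) converges in total variation to the corresponding marginal of this field.

For distinct points $x_1,\dots,x_n$, choose pairwise disjoint balls $B_{k_j}(x_j)$ and define
\begin{equation}\label{cordef}
\Big\langle\prod_j\cO_{i_j}(x_j)\Big\rangle=\EE\prod_j\lambda_{i_j}^{k_j}\psi_{i_j}\big(X_{B_{k_j}(x_j)}\big).
\end{equation}
This is finite by Lemma~\ref{osclem}. It does not change when a ball is replaced by one of its children, because $T\psi_i=\lambda_i\psi_i$. So it is independent of the choice of balls, and it is locally constant.

\medskip
\noindent{\bf Proof of Theorem~\ref{mainthm}, parts 1)--3):}
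For 1), take $k$ so negative that the points lie in different balls of radius $p^k$, and $m$ so large that they lie in $\Lambda_m$. The cut-off correlator is a ratio of two finite-dimensional Gaussian integrals. The denominator is the integral of (\ref{denseq}). In the numerator, for each marked ball, one factor $F_{k-r}$ is replaced by $\lambda_i^rh_{k-r}$, times $c_2^{-1}$ if $i=2$. By Lemma~\ref{obslem} and (\ref{Aeq}), the integrands converge uniformly, and the limit is the stated multiple of (\ref{cordef}).

For 2), apply the automorphism $h$ to (\ref{cordef}), with all balls small. The image of $B_k(x)$ has radius $p^k|h'(x)|$, and $\lambda_i^k=(p^k)^{-\Delta_i}$. This gives the covariance formula.

For 3), let $|x-y|=p^n$ and $B=B_n(y)$. The points $x$ and $y$ lie in different children of $B$, and the other points lie outside $B$. Conditioning on $X_B$ and on the variables outside $B$ shows that the correlator equals
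\[
\lambda_i^n\lambda_j^n\ \EE\big[\psi_i(X_B)\psi_j(X_B)\,G\big],
\]
where $G\in L^2$ is the product of the other factors. When there are no other points this is the two-point function in 2). In general, expand $\psi_i\psi_j=\sum_kC_{ijk}\psi_k$ in $L^2(\pi)$, with $C_{ijk}=\int\psi_i\psi_j\psi_k\,\dd\pi$. Since $\lambda_k^n\EE[\psi_k(X_B)G]$ is the correlator with $\cO_k(y)$ inserted, this gives the OPE. It converges absolutely by the Cauchy-Schwarz and Bessel inequalities.
\qed

\subsection{The random distributions}

Suppose $\Delta_i<d/2$, which always holds for $i=1$. For a test function $f$ put
\[
\cO_i^{(k)}(f)=\int f(x)\,\lambda_i^k\psi_i(X_{B_k(x)})\,\dd x .
\]
As $k$ decreases, this is a martingale for the $\sigma$-fields generated by the $X_B$ of radius at least $p^k$.

\begin{Lemma}\label{martlem}
As $k\to-\infty$, $\cO_i^{(k)}(f)$ converges in every $L^j$, $j<\infty$, to a limit $\cO_i(f)$. The mixed moments of these limits are the absolutely convergent integrals of (\ref{cordef}) against the test functions.
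\end{Lemma}

\pf
A mixed moment of order $n\ge2$ at level $k$ is the integral of the test functions against
\[
\EE\prod_j\lambda_{i_j}^k\psi_{i_j}(X_{B_k(x_j)}).
\]
At distinct points this equals (\ref{cordef}) for all sufficiently negative $k$. Let $\delta_j=\min_{l\ne j}|x_j-x_l|$. If $\delta_j>p^k$, the $j$-th ball may be enlarged to radius $\delta_j/p$ without changing the expectation. H\"older's inequality then bounds the expectation by $C\prod_j\delta_j^{-\Delta_{i_j}}$, uniformly in $k$.

This bound is locally integrable. Indeed, it is at most a finite sum of terms $C\prod_j|x_j-x_{\omega(j)}|^{-\Delta_{i_j}}$, over maps $\omega$ of $\{1,\dots,n\}$ without fixed points. Integrate over a large ball, starting with the variables that are not on a cycle of $\omega$. Each remaining cycle is the trace of a product of at least two kernels, and these are Hilbert-Schmidt because $2\Delta_{i_j}<d$. Hence the martingales are bounded in every $L^j$, and dominated convergence identifies the moments.
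\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{mainthm}, part 5):}
Let $i\in\{1,2\}$ with $\Delta_i<d/2$. If $f$ takes a constant value $f_B$ on each ball $B$ of radius $p^k$, then
\[
\int f(x)\,\lambda_i^rO_i(\sigma_{B_r(x)})\,\dd x=(q\lambda_i)^k\sum_Bf_BS_B .
\]
Condition on the variables in (\ref{denseq}). The $S_B$ become independent, and $O(q^{-k})$ of them contribute. By Lemma~\ref{explem}, the mean square distance between the sum and its conditional expectation has upper limit at most
\[
C_f\,q^{-k}(q\lambda_i)^{2k}=C_f\,(q\lambda_i^2)^k,
\]
which tends to zero as $k\to-\infty$. For fixed $k$, the conditional expectation is
\[
(q\lambda_i)^k\sum_Bf_B\,\lambda_i^{r-k}(h_{k-r}/F_{k-r})(X_B).
\]
By Lemma~\ref{obslem}, it converges in law to $c_i\cO_i^{(k)}(f)$, jointly for finitely many $i$ and $f$. Letting $k\to-\infty$ proves convergence in law to the fields $c_\phi\cO_1$ and, when $\Delta_2<d/2$, $\cO_2$.

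By Lemma~\ref{explem} at a fixed $k$ and H\"older's inequality, any finite family of smeared cut-off fields has exponential moments near the origin which stay bounded in the limit. So the moments converge. The limit has such exponential moments too, and it is therefore determined by its moments. These are given by Lemma~\ref{martlem}.

Finally, $\langle N_r[\phi^2](x)N_r[\phi^2](y)\rangle_{r,s}\ge0$ for $x,y\in\Lambda_s$. For points in different cells, conditioning on $X_B$, with $B$ the smallest ball containing both, turns it into the expectation of a square. By part 1) and Fatou's lemma, the lower limit of the second moment of $N_r[\phi^2]({\bf 1}_{\ZZ_p^d})$ is at least $\iint_{(\ZZ_p^d)^2}|x-y|^{-2\Delta_2}\dd x\,\dd y$. This is infinite if $\Delta_2\ge d/2$.
\qed

\medskip
The same formulas allow either cut-off to be removed with the other held fixed, since $A_m$ then converges by Lemma~\ref{prodlem}. So the two iterated limits exist and agree with the joint limit.

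\section{Nontriviality and the anomalous dimension}

\subsection{The four-point function}

\noindent{\bf Proof of Theorem~\ref{mainthm}, part 6):}
The variables $X_B$ and $\sigma_B$ inside $\Lambda_s$ form a finite ferromagnet to which the GHS inequality applies. So the connected four-point function of $\phi$ is nonpositive, and the same holds for $\cO_1$ by part 1). Now take points of $\ZZ_p^d$ with $|x_1-x_2|=|x_3-x_4|=p^{-n}$ and $|x_1-x_3|=1$. The two balls of radius $p^{-n}$ are at distance $2n$ in $\mathbb T$. Hence the connected four-point function of $\cO_1$ equals
\[
\sum_{k\ge2}C_{11k}^2\,(\lambda_k/a^2)^{2n}-2 .
\]
Since $\lambda_k\le\lambda_2<a^2$, this is negative for large $n$. The function is locally constant, so its integral over $(\ZZ_p^d)^4$ is strictly negative. By part 5), $c_\phi^4$ times this integral is the fourth cumulant.
\qed

\subsection{The dimensions}

\noindent{\bf Proof of Theorem~\ref{mainthm}, part 4):}
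The equalities and inequalities restate Lemmas~\ref{osclem} and~\ref{oddlem} and Propositions~\ref{hypprop} and~\ref{etaprop}. In particular, $\lambda_2^3\le a^2/q$ reads $3\Delta_2\ge d+2[\phi]=6[\phi]+\epsilon$. It remains to treat the limit $\epsilon\to0$, that is, $a\downarrow q^{-1/4}$.

The fixed point $F_*$ has the form (\ref{lapeq}) with $\kappa_1=\kappa$. Its variance is at most $K^2$, and the constant $K$ in (\ref{loweq}) can be chosen uniformly for $a$ near $q^{-1/4}$. The steps in the proof of Lemma~\ref{omegalem} on compactness and on the behavior at infinity therefore apply to the functions $F_*/F_*(0)$ as $a$ varies. Every limit point is either $1$ or a multiple of a nontrivial fixed point for $\epsilon=0$. The latter is excluded by Proposition~\ref{nogoprop}. The fixed point equation then gives $F_*(0)\to1$. So $F_*\to1$ locally uniformly, with $F_*\le C_\delta e^{\delta x^2}$ uniformly, for every $\delta>0$.

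It follows that $F_*^{(q-1)/2}PF_*^{(q-1)/2}$ converges in Hilbert-Schmidt norm to the operator $P$ at $a=q^{-1/4}$. Hence $\lambda_k\to q^{-k/4}$, and up to sign $F_*^{(q+1)/2}\psi_k$ converges in $L^2(\gamma)$ to the normalized Hermite polynomial ${\rm He}_k/\sqrt{k!}$. The Cauchy-Schwarz inequality in $\lambda_kF_*\psi_k=P(F_*^q\psi_k)$ gives a uniform bound $|F_*\psi_k|\le Ce^{cx^2}$ with $c<1/4$. Inserting such a bound in the same equation replaces $c$ by any number above $a^2c/(1-2\tau c)$. Iterating, we may take $c$ arbitrarily small. Since $u'$ is a multiple of $\psi_3$ and $q+1\ge3$, dominated convergence gives
\[
\frac{[u'^2]_2\,[x^2]_2}{[xu']_2^2}\longrightarrow
\frac{\int{\rm He}_3^2{\rm He}_2\,\dd\gamma\ \int x^2{\rm He}_2\,\dd\gamma}{\big(\int x\,{\rm He}_3{\rm He}_2\,\dd\gamma\big)^2}=\frac{36\cdot2}{6^2}=2 .
\]
On the other hand, by (\ref{id1})--(\ref{id3}) the left-hand side equals
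\[
\frac{\lambda_2-qb^2}{a^2-\lambda_2}\cdot\frac{\lambda_2^2-q^{-2}}{qb^2\lambda_2(1-q^{-1})}.
\]
The second factor tends to $1$, and $qb^2=a^2p^{-\epsilon}$. Therefore $1-\lambda_2/a^2\sim\frac13(1-p^{-\epsilon})$. This means
\[
\Delta_2=2[\phi]+\frac\epsilon3+o(\epsilon)=\frac d2-\frac\epsilon6+o(\epsilon),
\]
which completes the proof of Theorem~\ref{mainthm}.
\qed

\end{document}
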